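# The fourth moment of Hecke cusp forms of half-integral weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** The random wave model predicts that the fourth moment of an $L^2$-normalized holomorphic Hecke cusp form of large weight tends to $2$. We prove this on average for the eigenforms of half-integral weight in Kohnen's plus space. The result is unconditional, has a power saving, and holds for weights in $(K,K+K^\theta]$ for any $\theta>2/3$.

## 1. Introduction

**1.1. The problem and earlier work.** A holomorphic Hecke cusp form of large weight is expected to behave like a complex Gaussian random function, so its normalized fourth moment should tend to $2$. For integral weight $k$ and level one, this was conjectured by Blomer, Khan and Young [B-K-Y], who proved the bound $k^{1/3+\epsilon}$. Khan [Kh] obtained the value $2$ on average over $K<k\le 2K$, and Liu [L] shortened the interval to length $K^{3/4+\epsilon}$. Zenz [Z] showed under GRH that the moment is bounded. These works start from Watson's formula, which turns the moment into a sum of $L$-values. For Maass forms of weight $0$, see the recent preprint [RW].

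In half-integral weight no such formula is known, and the Fourier coefficients are not multiplicative. Lester and Radziwiłł [L-R] discuss these obstacles, and prove equidistribution of the $L^2$-mass under GRH. For the fourth moment, Steiner's sup-norm estimate [S] gives the bound $k^{6/7+\epsilon}$. Even under the Lindelöf hypothesis, estimating the Fourier expansion by absolute values gives only $k^{1/2+\epsilon}$, because Waldspurger's formula does not see the signs of the coefficients. We know of no earlier asymptotic formula, even on average.

We prove the half-integral weight analogue of Khan's theorem, in short intervals. The cancellation between signs comes from class numbers of pairs of binary quadratic forms.

**1.2. The eigenforms.** Let $X=\Gamma_0(4)\backslash\mathbb H$, with the probability measure $d\mu=dx\,dy/(2\pi y^2)$. Let $k\ge6$ be an integer and put $\kappa=k+\frac12$.

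To each normalized Hecke eigenform $f$ of weight $2k$ for $SL_2(\mathbf Z)$ there corresponds an eigenform $g=\sum c(n)e(nz)$ in Kohnen's plus space of weight $\kappa$, unique up to a scalar [K-Z]. Here $c(n)=0$ unless $(-1)^kn\equiv0,1\pmod 4$. We take the $c(n)$ real, and normalize
$$G(z)=y^{\kappa/2}g(z)\qquad\text{by}\qquad\int_X|G|^2d\mu=1 .$$
Let $\mathcal B_k$ be the resulting basis. It has $k/6+O(1)$ elements.

Define $b(n)=b_g(n)$ by $c(n)=b(n)(4\pi)^{\kappa/2}\Gamma(\kappa)^{-1/2}n^{(\kappa-1)/2}$. Then
$$G(z)=\sum_{n\ge1}\frac{b(n)}{\sqrt n}\,w_\kappa(4\pi ny)^{1/2}e(nx),\qquad w_\sigma(v)=\frac{v^\sigma e^{-v}}{\Gamma(\sigma)}.\tag{1.1}$$

**1.3. The main theorem.** By a *test function* we mean a smooth $\psi$ on $X$ such that every $y^{a+b}\partial_x^a\partial_y^b\psi$ is bounded on $\mathbb H$. Constants and compactly supported smooth functions are examples.

**THEOREM 1.1.** *Let $2/3<\theta\le1$. There is a $\delta=\delta(\theta)>0$ such that for every test function $\psi$, all large $K$ and $K^\theta\le M\le K$,*
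$$\Big(\sum_{K<k\le K+M}|\mathcal B_k|\Big)^{-1}\sum_{K<k\le K+M}\ \sum_{g\in\mathcal B_k}\int_X\psi\,|G|^4d\mu=2\int_X\psi\,d\mu+O_{\psi,\theta}(K^{-\delta}).$$
*In particular, the mean value of $\|G\|_4^4$ is $2+O(K^{-\delta})$.*

**REMARK 1.1.** The average carries no harmonic weights, and the integral includes the cusps. By approximation, the mean value of $\int_\Omega|G|^4d\mu$ tends to $2\mu(\Omega)$ for every $\Omega\subseteq X$ whose boundary has measure zero.

**REMARK 1.2.** By Markov's inequality, $\|G\|_4\le C$ for all but a proportion $(2+o(1))C^{-4}$ of the forms. We do not prove that $\|G\|_4^4\to2$ for individual forms.

**1.4. Notation.** Let $\lambda(n)=\lambda_g(n)$ be the Hecke eigenvalues of $f$, normalized so that $\lambda(n)\ll n^\epsilon$. Put $\omega=\omega_g=L(1,\mathrm{sym}^2f)$. Then $k^{-\epsilon}\ll\omega\ll k^\epsilon$, see [H-L].

We write $n^*$ for the squarefree part of $n$. We put $\square(n)=1$ if $n$ is a square, and $\square(n)=0$ otherwise. The arbitrarily small number $\epsilon>0$ may change from line to line.

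Throughout, $\theta,K,M$ are as in Theorem 1.1, and
$$\delta_0=\min\left(\tfrac18,\tfrac{3\theta}2-1\right).$$
A smooth function $W$ is *admissible* if it is supported in a subinterval of $[K/2,3K]$ of length $O(M)$, and $W^{(m)}\ll_mM^{-m}$ for all $m\ge0$. For such a function we set
$$\langle a\rangle_W=\frac1{KM}\sum_kW(k)\sum_{g\in\mathcal B_k}a(g).$$

**1.5. Plan of the proof, and statement of Theorem 1.2.** The arithmetic input is the following estimate.

**THEOREM 1.2.** *Let $r,n_1,\dots,n_4$ be positive integers, and put $P=n_1n_2n_3n_4$. Assume that $n_1n_2$ and $n_3n_4$ are not both squares. For admissible $W$,*
$$\big\langle\omega\lambda(r)b(n_1)b(n_2)b(n_3)b(n_4)\big\rangle_W\ll(KPr)^\epsilon\left(\square(P)+\frac1{((n_1n_2)^*(n_3n_4)^*)^{1/4}}+\frac{r^{1/2}P^{1/4}}{K^{1/2}M^{3/2}}\right).$$

A product of two coefficients is a period of $f$, so a spectral sum of products of four is a sum over pairs of quadratic forms. This idea is due to Biró [B1], who proved such a formula for Maass forms of weight $1/2$. Section 2 gives a holomorphic version; related sums over pairs of geodesics appear in [Ka]. In Section 3 we average over $k$. Only pairs of nearly coincident geodesics survive, and we count them by the bound behind Linnik's basic lemma (see [E-L-M-V], and also [B2]).

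In Section 4 we deduce that, on average, $|G|^4$ behaves on horocycles like $2A(y)^2$, where
$$A(y)=\int_0^1|G(x+iy)|^2dx=\sum_{n\ge1}\frac{b(n)^2}{n}w_\kappa(4\pi ny).$$
In Section 5 we move the integral over $X$ to low horocycles by inserting an incomplete Eisenstein series, a device of Holowinsky [H]. On these horocycles, an upper bound for $\|G\|_4$ already forces $A(y)$ to be close to $1$ in mean square. Finally we remove the weight $\omega$.

## 2. Cycle integrals and pairs of quadratic forms

We list the known results we need in Subsection 2.1 and evaluate an integral in Subsection 2.2. The goal of the section is Lemma 2.3.

**2.1. Known results and a crude bound.** Let $\Gamma=PSL_2(\mathbf Z)$. For $\Delta>0$ let $\mathcal Q_\Delta$ be the set of integral binary quadratic forms of discriminant $\Delta$. Let $\Gamma_Q$ be the stabilizer of $Q\in\mathcal Q_\Delta$, and let $C_Q$ be the oriented geodesic joining the roots of $Q$, taken modulo $\Gamma_Q$.

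Let $D$ be a fundamental discriminant with $(-1)^kD>0$. We write $\chi_D$ both for the Kronecker symbol and for the genus character on forms. The latter is $\Gamma$-invariant and takes values in $\{0,\pm1\}$.

In the normalization of [K-Z] and [Ko], the Petersson norms are
$$(g,g)=\frac\pi3,\qquad (f,f)=\frac{\Gamma(2k)\,\omega}{2\pi^2(4\pi)^{2k-1}}.\tag{2.1}$$
The Shimura relation and the Kohnen–Zagier formula [K-Z] read
$$b(|D|l^2)=b(|D|)\sum_{e|l}\frac{\mu(e)\chi_D(e)}{\sqrt e}\lambda(l/e),\qquad b(|D|)^2=\frac{\pi^2}{6}\,\frac{L(\frac12,f\otimes\chi_D)}{\omega}.\tag{2.2}$$
Let $m\ge1$ with $(-1)^km\equiv0,1\pmod4$, and put $\Delta=|D|m$. Kohnen's formula [Ko, Theorem 3] states that
$$\frac{c(|D|)c(m)}{(g,g)}=\pm\frac{2^k}{(f,f)}\sum_{Q\in\Gamma\backslash\mathcal Q_\Delta}\chi_D(Q)\int_{C_Q}f(z)Q(z,1)^{k-1}dz.\tag{2.3}$$
The sign depends only on $k$, and $\Delta$ may be a square.

For $(Q,Q')\in\mathcal Q_\Delta\times\mathcal Q_{\Delta'}$, define the codiscriminant $t\in\mathbf Z$ by
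$$\mathrm{disc}(xQ+yQ')=\Delta x^2+2txy+\Delta'y^2.$$
We have $t^2=\Delta\Delta'$ exactly when $Q$ and $Q'$ have a common root. For other $t$, the number $h(\Delta,\Delta',t)$ of $\Gamma$-classes of pairs with codiscriminant $t$ satisfies
$$h(\Delta,\Delta',t)\ll a\,\big(\Delta\Delta'(1+|t|)\big)^\epsilon,\tag{2.4}$$
where $a^2$ is the largest square dividing $\gcd(\Delta,2t,\Delta')$. This is [E-L-M-V, Proposition 3.4], a bound going back to Venkov and Pall for embeddings of a nondegenerate binary form into a fixed ternary form. We apply it to the ternary form $\mathrm{disc}$, whose integral special orthogonal group contains $\Gamma$ with finite index.

**LEMMA 2.1.** *For $n\ge1$,*
$$\sum_{k\le3K}\sum_{g\in\mathcal B_k}b(n)^4\ll(Kn)^\epsilon K(K+n).$$

*Proof.* By (2.2) it suffices to bound the sum of $L(\frac12,f\otimes\chi_D)^2$, where $|D|\le n$. The approximate functional equation has length $(K|D|)^{1+\epsilon}$, and Mellin inversion separates its weight from $k$. The claim then follows from the large sieve inequality [D-I, Theorem 2]:
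$$\sum_{k\le3K}\sum_f\omega^{-1}\Big|\sum_{N<m\le2N}a_m\lambda(m)\Big|^2\ll(K^2+N^{1+\epsilon})\sum|a_m|^2.\qquad∎$$

**2.2. A double integral.** For $h=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in SL_2(\mathbf R)$ put
$$\alpha(h)=\tfrac12\big(a+d+i(c-b)\big).$$
Let $a_s=\mathrm{diag}(e^{s/2},e^{-s/2})$ and
$$\beta_k=\int_{\mathbf R}(\cosh u)^{-2k}du=\frac{\sqrt\pi\,\Gamma(k)}{\Gamma(\kappa)}.$$
For $\mathrm{Re}\,\eta\ge0$, $|\mathrm{Im}\,\eta|\le\pi/2$, $\eta\ne0$, define
$$\Lambda_k(\eta)=\int_0^\infty\frac{e^{-k(x+\eta)}\,dx}{\sqrt{(1-e^{-x})(1-e^{-x-2\eta})}}.\tag{2.5}$$
For $\eta>0$ this is a standard integral for the Legendre function of the second kind of degree $k-1$ at $\cosh\eta$. Thus
$$\Lambda_k(\eta)=\frac{\Gamma(k)^2}{2\Gamma(2k)}\,p^{-2k}\,{}_2F_1(k,k;2k;p^{-2}),\qquad p=\cosh\frac\eta2.\tag{2.6}$$

**LEMMA 2.2.** *Suppose that $\xi=ad+bc\ne\pm1$. There is an $\eta$, independent of $k$ and either positive or in $i[-\frac\pi2,\frac\pi2]$, such that $\cosh\eta=|\xi|$ and*
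$$\iint_{\mathbf R^2}\alpha(a_sha_{s'})^{-2k}ds\,ds'=4\beta_k(\mathrm{sgn}\,\xi)^k\Lambda_k(\eta).$$
*Here $\mathrm{sgn}\,0=1$. The integral of the absolute value is finite, and it is $O_k(|\xi|^{-k})$ for $|\xi|\ge2$.*

*Proof.* Right multiplication by $\begin{pmatrix}0&-1\\1&0\end{pmatrix}$ changes the sign of $\xi$ and multiplies $\alpha$ by $i$. This matrix also conjugates $a_s$ to $a_{-s}$. So we may assume $\xi\ge0$.

We have $ad=(\xi+1)/2$ and $bc=(\xi-1)/2$. Replacing $h$ by $-h$ if needed, we have $a,d>0$. Put $s=u+v$ and $s'=u-v$, so that $ds\,ds'=2\,du\,dv$ and
$$2\alpha(a_sha_{s'})=ae^u+de^{-u}+i(ce^{-v}-be^v).$$
After translating $u$ and $v$, we get $2|\alpha|^2=1+|ad|\cosh2u+|bc|\cosh2v$. This gives the last assertion.

Write $p=\cosh(\eta/2)$ and $q=\sinh(\eta/2)$. If $\xi<1$, then $\alpha=p\cosh u+q\cosh v$ for one of the two imaginary choices of $\eta$.

If $\xi>1$, then $\alpha=p\cosh u+iq\sinh v$, after changing the sign of $v$ if needed. We move $v$ to the line $\mathrm{Im}\,v=-\pi/2$. The real part of $\alpha$ stays positive on the way, and we again reach $p\cosh u+q\cosh v$.

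For $\eta>0$, the gamma integral gives
$$\iint\frac{du\,dv}{(p\cosh u+q\cosh v)^{2k}}=\frac4{\Gamma(2k)}\int_0^\infty K_0(px)K_0(qx)x^{2k-1}dx .$$
By [G-R, 6.576.4], the last integral equals $2^{2k-3}\Gamma(k)^4\Gamma(2k)^{-1}p^{-2k}\,{}_2F_1(k,k;2k;p^{-2})$. By (2.6) and the duplication formula, the left side is therefore $2\beta_k\Lambda_k(\eta)$.

Since $\mathrm{Re}(q/p)\ge0$, both sides of this identity are continuous on the domain of (2.5) and holomorphic in its interior. So it holds for imaginary $\eta$ as well. ∎

**2.3. The summation formula.**

**LEMMA 2.3.** *Let $(D,m)$ and $(D',m')$ be as in (2.3). Suppose that $\Delta=|D|m$ and $\Delta'=|D'|m'$ are not both squares, and put $T=\sqrt{\Delta\Delta'}$. Then*
$$\sum_{g\in\mathcal B_k}\omega\,b(|D|)b(m)b(|D'|)b(m')=\frac{\pi^2(2k-1)}{36\sqrt T}\sum_{(Q,Q')}\chi_D(Q)\chi_{D'}(Q')(\mathrm{sgn}\,t)^k\Lambda_k(\eta)+O\big(\square(\Delta\Delta')\,kT^\epsilon\big).$$
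*The sum is over the $\Gamma$-classes of pairs in $\mathcal Q_\Delta\times\mathcal Q_{\Delta'}$ with codiscriminant $t\ne\pm T$. The number $\eta$ is as in Lemma 2.2, depends only on the pair, and satisfies $\cosh\eta=|t|/T$.*

*Proof.* Put $\tilde f(h)=f(hi)(ci+d)^{-2k}$. Choose $h_Q\in SL_2(\mathbf R)$ with $(Q\circ h_Q)(x,y)=\sqrt\Delta\,xy$, and set
$$R_f=\sum_{Q\in\Gamma\backslash\mathcal Q_\Delta}\chi_D(Q)\int_{\Gamma_Q\backslash\mathbf R}\tilde f(h_Qa_s)\,ds .$$
Define $R'_f$ in the same way from $(D',m')$.

The substitution $z=h_Q(ie^s)$ shows that the sum in (2.3) is $i^k\Delta^{(k-1)/2}R_f$, up to a sign fixed by the convention for orientations. Hence
$$b(|D|)b(m)=\varepsilon_k\,\frac\pi3\,\frac{2^k\Gamma(\kappa)}{(4\pi)^\kappa}\,\frac{R_f}{\Delta^{1/4}(f,f)},\qquad|\varepsilon_k|=1 .$$
Multiply this by the complex conjugate of the same identity for $(D',m')$, and use (2.1). The left side of the lemma becomes
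$$\frac{\pi^3}{36\beta_k\sqrt T}\sum_f\frac{R_f\overline{R'_f}}{(f,f)}.\tag{2.7}$$

We insert the reproducing kernel
$$\sum_f\frac{\tilde f(h)\overline{\tilde f(h')}}{(f,f)}=\frac{2k-1}{4\pi}\sum_{\gamma\in\Gamma}\alpha(h'^{-1}\gamma h)^{-2k}$$
and unfold. Together with the classes of $Q$ and $Q'$, the double cosets $\Gamma_{Q'}\backslash\Gamma/\Gamma_Q$ parametrize the classes of pairs.

A pair with $t\ne\pm T$ has trivial stabilizer. It gives the integral of Lemma 2.2 with $h=h_{Q'}^{-1}h_Q$, for which $\xi=t/T$. The last assertion of that lemma and (2.4) justify the unfolding. These pairs give the stated sum.

If $t=\pm T$, then $\Delta\Delta'$ is a square, so neither $\Delta$ nor $\Delta'$ is one. The common root is then irrational, and $Q$ and $Q'$ are proportional. The unfolded integral has absolute value $2\beta_k\ell(Q)$, where $\ell(Q)=\ell(Q')$ is the length of $C_Q$. Each of $Q,Q'$ determines the other up to sign. By the class number formula, the sum of these lengths is $\ll\min(\Delta,\Delta')^{1/2+\epsilon}\le T^{1/2+\epsilon}$. In (2.7) this gives the error term. ∎

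## 3. Proof of Theorem 1.2

We restrict $k$ to one parity class and treat the two classes separately.

**3.1. Summation over the weight.**

**LEMMA 3.1.** *Let $\eta$ be as in Lemma 2.2, and put $\rho=|\sinh(\eta/2)|$. For fixed $0<\sigma\le\frac12$ and $B>0$,*
$$\sum_kW(k)(2k-1)\Lambda_k(\eta)\ll_{\sigma,B}KM\,(K\rho)^{-\sigma}(1+M\rho)^{-B}.$$

*Proof.* We first show that for $x\ge0$,
$$\sum_kW(k)(2k-1)e^{-k(x+\eta)}\ll KM\,e^{-Kx/4}(1+M\rho)^{-B-1}.$$
For $\eta>0$ this follows from $e^{-k\eta}\le(1+\rho)^{-2k}$. For imaginary $\eta$ we have $\rho\asymp|\eta|\le\pi/2$. The $m$-th derivative of $W(k)(2k-1)e^{-kx}$ in $k$ is $\ll KM^{-m}e^{-Kx/4}$, so repeated summation by parts gives the bound.

In both cases $|1-e^{-x-2\eta}|\gg\min(1,x+\rho)$. The lemma now follows from (2.5) and
$$\int_0^\infty\frac{e^{-Kx/4}\,dx}{\sqrt{\min(1,x)\min(1,x+\rho)}}\ll\big(K\min(1,\rho)\big)^{-\sigma}.\qquad∎$$

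**3.2. Summation over the codiscriminant.** Under the assumptions of Lemma 2.3, we claim that
$$\big\langle\omega\,b(|D|)b(m)b(|D'|)b(m')\big\rangle_W\ll(KT)^\epsilon\left(\square(\Delta\Delta')+\frac1{(\Delta^*\Delta'^*)^{1/4}}+\frac{T^{1/2}}{K^{1/2}M^{3/2}}\right).\tag{3.1}$$

For a pair with codiscriminant $t\ne\pm T$ we have
$$\rho^2=\frac{\big||t|-T\big|}{2T}\gg T^{-2},$$
because $|t^2-T^2|\ge1$. Apply Lemma 3.1 and (2.4). Since $|t|\le T(1+2\rho^2)$, the factor $(1+|t|)^\epsilon$ is absorbed by $T^\epsilon$ and the decay in $\rho$.

Fix the number $a$ of (2.4), which has $O(T^\epsilon)$ possible values. Then $t\in\frac a2\mathbf Z$. For the $O(1)$ values with $||t|-T|\le a$, take $\sigma=\epsilon$. For the others take $\sigma=\frac12$ and compare the sum with an integral. The contribution of $a$ to the left side of (3.1) is
$$\ll\frac{aT^\epsilon}{\sqrt T}\left(1+\frac Ta\int_0^\infty\frac{dx}{(K^2x)^{1/4}(1+M^2x)^2}\right)\ll T^\epsilon\left(\frac a{\sqrt T}+\frac{T^{1/2}}{K^{1/2}M^{3/2}}\right).$$
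As $a^2$ divides both $\Delta$ and $\Delta'$, we have $a/\sqrt T\le(\Delta^*\Delta'^*)^{-1/4}$. This proves (3.1).

**3.3. General indices.** We may assume $(-1)^kn_i=D_il_i^2$ with fundamental discriminants $D_i$, since otherwise $b(n_i)=0$. Möbius inversion in (2.2) gives
$$\lambda(l)b(|D|)=\sum_{e|l}\frac{\chi_D(e)}{\sqrt e}\,b(|D|l^2/e^2).$$

Apply (2.2) to the four coefficients, multiply out the Hecke eigenvalues, and use the last identity with $D=D_4$. This writes $\lambda(r)b(n_1)\cdots b(n_4)$ as a linear combination of the products
$$b(|D_1|)\,b(|D_2|)\,b(|D_3|)\,b(|D_4|l^2),\qquad l\mid rl_1l_2l_3l_4 .$$
The coefficients do not depend on $g$, or on $k$ within its parity class. Their absolute values sum to $O((Pr)^\epsilon)$.

For $\Delta=D_1D_2$ and $\Delta'=D_3D_4l^2$ we have
$$\Delta^*=(n_1n_2)^*,\qquad\Delta'^*=(n_3n_4)^*,\qquad\Delta\Delta'\le Pr^2.$$
Theorem 1.2 follows from (3.1). ∎

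## 4. The fourth power on horocycles

Subsection 4.1 counts the quadruples that arise when $|G|^4$ is expanded. In Subsection 4.2 we combine these counts with Theorem 1.2.

**4.1. Counting quadruples.** Let $1\le H\ll N$ and $j\in\mathbf Z$. Let $\mathcal N$ be the set of quadruples of positive integers with
$$n_i\asymp N,\qquad n_i-n_1\ll H,\qquad n_1+n_4-n_2-n_3=j.\tag{4.1}$$
It has $O(NH^2)$ elements, and it is empty unless $j\ll H$. Call a quadruple *diagonal* if $\{n_1,n_4\}=\{n_2,n_3\}$. This forces $j=0$.

**LEMMA 4.1.** *(i) The sum of $((n_1n_2)^*(n_3n_4)^*)^{-1/4}$ over the quadruples in $\mathcal N$ for which $P$ is not a square is $O(N^{1/2+\epsilon}H^{7/4})$.*

*(ii) The number of non-diagonal quadruples in $\mathcal N$ for which $P$ is a square is $O\big(N^{1+\epsilon}+H^2(1+j^2+H^4N^{-2})\big)$.*

*(iii) The number of diagonal quadruples in $\mathcal N$ for which $n_1n_4$ is a square is $O(N^{1+\epsilon})$.*

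*Proof.* Let $0\ne h\ll N$. Below, $n$ and $n+h$ are positive and $O(N)$.

If $(n(n+h))^*=s$, then $(2n+h)^2-sz^2=h^2$ for some integer $z$. For given $s$ this norm equation has $O(N^\epsilon)$ solutions in our range. The case $s=1$ gives (iii). It also follows that, for any interval $J$ of length $O(H)$,
$$\sum_{n\in J}\big((n(n+h))^*\big)^{-1/4}\ll N^\epsilon H^{3/4}.\tag{4.2}$$

Next write $n=eu$ and $n+h=ev$, where $e=\gcd(n,h)$. Then $(n(n+h))^*=u^*v^*$, and $(u^*v^*)^{-1/4}\le(u^*)^{-1/2}+(v^*)^{-1/2}$. Since $\sum_{u\le U}(u^*)^{-1/2}\ll U^{1/2}\log2U$, summing over $e\mid h$ gives
$$\sum_{n\ll N}\big((n(n+h))^*\big)^{-1/4}\ll N^{1/2+\epsilon}.\tag{4.3}$$

For (i), put $n_2=n_1+h$, so that $n_4=n_3+h+j$. If $h\ne0,-j$, use (4.2) for $n_3$ and then (4.3) for $n_1$. There are $O(H)$ values of $h$, which gives the stated bound.

The numbers $h$ and $h+j$ cannot both vanish, since $P$ is not a square. If exactly one vanishes, apply (4.3) to the other pair. These terms contribute $O(N^{1/2+\epsilon}H)$.

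For (ii), write the quadruple as $(n,\,n+h,\,n+h',\,n+h+h'+j)$. Put $U=n_1n_4$ and $U'=n_2n_3$, so that
$$U'-U=hh'-jn,\qquad U+U'=2n^2+(2h+2h'+j)n+hh'.$$
If $P=UU'$ is a square, then $u=(\sqrt U-\sqrt{U'})^2$ is an integer with $0\le u\ll j^2+H^4N^{-2}$. It satisfies
$$(hh'-jn)^2=u\big(2(U+U')-u\big).$$
For given $h,h',u$, this equation has at most two solutions $n$, unless it holds identically. Comparing the leading and constant coefficients, an identity requires $hh'=u=j^2/4$. For $j=0$ this makes the quadruple diagonal. For $j\ne0$ it leaves $O(N^\epsilon)$ pairs $(h,h')$, each with $O(N)$ values of $n$. ∎

**4.2. Extracting the diagonal.** Let $\phi$ be smooth and supported in $[1,2]$, with $\phi^{(m)}\ll_m1$. For $Y>0$ put
$$I_j=\int_0^\infty\!\!\int_0^1\phi(y/Y)\,e(-jx)\,|G(z)|^4\,\frac{dx\,dy}y .$$
Let $\mathcal E_j=I_j$ for $j\ne0$, and let
$$\mathcal E_0=I_0-2\int_0^\infty\phi(y/Y)A(y)^2\,\frac{dy}y .$$

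**LEMMA 4.2.** *Let $W$ be admissible.*

*(i) If $K^{-1}\le Y\le1$, $|j|\le K^\epsilon/Y$ and $r\le K$, then*
$$\langle\omega\lambda(r)\mathcal E_j\rangle_W\ll r^{1/2}Y^{-3}K^{-\delta_0+O(\epsilon)}.$$

*(ii) If $1\ll Y\le K$, then*
$$\langle\omega I_0\rangle_W\ll K^\epsilon\big(1+YK^{1/2}M^{-1}\big).$$

*Proof.* By (1.1),
$$I_j=\sum_{n_1+n_4-n_2-n_3=j}b(n_1)b(n_2)b(n_3)b(n_4)\,V(k),$$
where, with $S=n_1+n_2+n_3+n_4$,
$$V(k)=P^{-1/2}\,\frac{\Gamma(\kappa+\frac12)}{2\sqrt\pi\,\Gamma(\kappa)}\left(\frac{256P}{S^4}\right)^{\kappa/2}\int_0^\infty\phi\Big(\frac v{2\pi SY}\Big)w_{2\kappa}(v)\frac{dv}v.\tag{4.4}$$

*Localization.* Put $N=K/Y$ and $H=1+NK^{-1/2+\epsilon}$. For some absolute $c>0$ we have
$$w_\sigma(v)\ll\sqrt\sigma\,e^{-c(v+\sigma)}\quad\text{for }v\notin[\sigma/2,2\sigma],\qquad\frac{256P}{S^4}\le\exp\Big(-c\sum_i\Big(\frac{4n_i}S-1\Big)^2\Big).$$
Lemma 2.1 gives $b(n)\ll Kn$. So the quadruples outside (4.1) contribute $O(K^{-B})$ for every $B$.

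*Smoothness in $k$.* For a quadruple in $\mathcal N$ and real $k\asymp K$, we claim that
$$V^{(m)}(k)\ll_mK^{1/2}N^{-2}K^{-m}.\tag{4.5}$$
The gamma quotient in (4.4) has $m$-th derivative $O(K^{1/2-m})$. The next factor is $e^{-\kappa x}$ with $x\ge0$, and its $m$-th derivative is $O(K^{-m})$ uniformly in $x$.

By Mellin inversion, the integral in (4.4) equals
$$\frac1{2\pi}\int_{\mathbf R}\tilde\phi(i\tau)(2\pi SY)^{i\tau}\frac{\Gamma(2\kappa-i\tau)}{\Gamma(2\kappa)}d\tau,$$
where the Mellin transform $\tilde\phi$ decays rapidly. The quotient here has modulus at most $1$. For $m\ge1$, the $m$-th derivative of its logarithm in $\kappa$ is $O(|\tau|K^{-m})$. This proves (4.5).

Thus $K^{-1/2}N^2VW$ is admissible, uniformly in the quadruple.

*Quadruples for which $P$ is not a square.* By Theorem 1.2 and Lemma 4.1(i), they contribute to $\langle\omega\lambda(r)I_j\rangle_W$ an amount
$$\ll K^\epsilon\big(K^{1/2}N^{-3/2}H^{7/4}+r^{1/2}H^2M^{-3/2}\big).\tag{4.6}$$

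*Exceptional quadruples.* By these we mean the quadruples counted in parts (ii) and (iii) of Lemma 4.1. We use $|b(n_1)\cdots b(n_4)|\le\sum b(n_i)^4$ and Lemma 2.1. Taken with absolute values, they contribute
$$\ll K^\epsilon\,\frac{K^{1/2}}{N^2}\Big(N+H^2\big(1+j^2+H^4N^{-2}\big)\Big)\frac{K+N}M.\tag{4.7}$$

*Proof of (i).* For $j=0$, the diagonal terms sum to $2\int\phi(y/Y)A(y)^2dy/y$, minus the terms in which all four $n_i$ are equal. The latter are exceptional. Hence, for every $j$, the average of $\omega\lambda(r)\mathcal E_j$ is bounded by the sum of (4.6) and (4.7).

Here $N\ge K$ and $H\ll NK^{-1/2+\epsilon}$, so this sum is
$$\ll K^{O(\epsilon)}\big(K^{-1/8}Y^{-1/4}+r^{1/2}KM^{-3/2}Y^{-2}+K^{1/2}M^{-1}Y^{-3}\big).$$
Since $KM^{-3/2}\le K^{-\delta_0}$ and $K^{1/2}M^{-1}\le K^{-1/6}$, part (i) follows.

*Proof of (ii).* Now $N\ll K$ and $H^2\ll K^\epsilon N$. So (4.6) with $r=1$ is $\ll K^\epsilon(1+K^{1/2}/N)$, and (4.7) is $\ll K^{3/2+\epsilon}/(NM)$.

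There remain the $O(NH)$ diagonal quadruples for which $n_1n_4$ is not a square. Apply Theorem 1.2 to them in the order $(n_1,n_4,n_2,n_3)$. Its right side is $O(K^\epsilon)$, so they contribute
$$\ll K^{1/2+\epsilon}H/N\ll K^\epsilon(1+K^{1/2}/N).$$
Substituting $N=K/Y$ gives (ii). ∎

## 5. Proof of Theorem 1.1

In this section $W$ is admissible and nonnegative. We put
$$\Phi_g=\int_X\psi\,|G|^4d\mu-2\int_X\psi\,d\mu .$$

**5.1. Upper bounds, including the cusps.** The cusps $\infty,0,\frac12$ have the scaling maps
$$\sigma_\infty z=z,\qquad\sigma_0z=-\frac1{4z},\qquad\sigma_{1/2}z=\frac12-\frac1{4z}.$$
For some $y_0>0$, their images of the region $0\le x\le1$, $y\ge y_0$ cover $X$. On these images the invariant height
$$\mathrm{ht}(z)=\max_{\mathfrak a}\max_{\gamma\in\Gamma_0(4)}\mathrm{Im}\,\sigma_{\mathfrak a}^{-1}\gamma z$$
is comparable to $y$.

Let $G^\pm(z)=\frac12\big(G(z)\pm G(z+\frac12)\big)$. In our normalization, the expansions of a plus space form at the other two cusps [K-Z] say that
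$$|G(\sigma_0z)|=\sqrt2\,|G^+(z/4)|,\qquad|G(\sigma_{1/2}z)|=\sqrt2\,|G^-(z/4)|.\tag{5.1}$$

**LEMMA 5.1.** *For $K/2\le k\le3K$ and $g\in\mathcal B_k$ we have $\sup|G|^2\ll K^{3/2+\epsilon}$. Moreover, for $0<Y\le1$,*
$$\big\langle\|G\|_4^4\big\rangle_W\ll K^\epsilon,\qquad\Big\langle\int_X\min\big(1,\sqrt{Y\,\mathrm{ht}}\big)|G|^4d\mu\Big\rangle_W\ll K^\epsilon\Big(\sqrt Y+\frac{K^{1/2}}M\Big).$$

*Proof.* By (5.1) it suffices to estimate $G$ on the strip $0\le x\le1$, $y\ge y_0/4$. There the terms of (1.1) with $n>CK$ are negligible, for a large constant $C$. Also $G$ is exponentially small in $y$ for $y\ge K$.

For fixed $c>0$ we have $\int_c^\infty A(y)y^{-2}dy\ll_c1$, by the normalization of $G$. If $c$ is small, each term with $n\le CK$ contributes $\gg b(n)^2/K$ to this integral. Hence $\sum_{n\le CK}b(n)^2\ll K$. Since $w_\kappa\ll\sqrt K$, Cauchy's inequality in (1.1) gives the bound for the supremum.

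By Lemma 4.2(ii), positivity and $\omega\gg K^{-\epsilon}$, we have for $1\ll Y'\le K$
$$\Big\langle\int_{y\asymp Y'}\int_0^1|G|^4\frac{dx\,dy}{y^2}\Big\rangle_W\ll K^\epsilon\Big(\frac1{Y'}+\frac{K^{1/2}}M\Big).$$
Summing over dyadic $Y'$, with and without the factor $\min(1,\sqrt{YY'})$, gives the other two bounds. ∎

**5.2. Low horocycles.** Fix a smooth $\phi\ge0$ supported in $[1,2]$ with $\int\phi(y)dy/y=1$. For $0<Y\le1$ put
$$E_Y(z)=2\pi\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(4)}\mathrm{Im}(\gamma z)\,\phi\big(\mathrm{Im}(\gamma z)/Y\big).$$
For a bounded function $F$ on $X$, unfolding gives
$$\int_XFE_Y\,d\mu=\int_0^\infty\!\!\int_0^1F(z)\,\phi(y/Y)\frac{dx\,dy}y.\tag{5.2}$$

**LEMMA 5.2.** *We have*
$$E_Y(z)-1\ll\min\big(1,\sqrt{Y\,\mathrm{ht}(z)}\big),\qquad\int_0^\infty(A(y)-1)^2\frac{dy}{y^2}\ll\|G\|_4^4 .$$

*Proof.* For $\chi\in C_c^\infty(0,\infty)$ put
$$E(z|\chi)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(4)}\chi(\mathrm{Im}\,\gamma z),\qquad\hat\chi(s)=\int_0^\infty\chi(y)y^{-s-1}dy.$$
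The Eisenstein series $E(z,s)$ of $\Gamma_0(4)$ at $\infty$ has no pole in $\mathrm{Re}\,s\ge\frac12$ other than $s=1$, see [I, Chapter 11]. Hence
$$E(z|\chi)-\frac{\hat\chi(1)}{2\pi}=\frac1{2\pi}\int_{\mathbf R}\hat\chi(\tfrac12+i\tau)E(z,\tfrac12+i\tau)\,d\tau.\tag{5.3}$$

Take $\chi(y)=2\pi y\,\phi(y/Y)$. Then $\hat\chi(1)=2\pi$ and $\hat\chi(\frac12+i\tau)\ll\sqrt Y(1+|\tau|)^{-3}$. By [I, Proposition 7.2], for $U\ge1$,
$$\int_{-U}^U|E(z,\tfrac12+i\tau)|^2d\tau\ll U^2+U\,\mathrm{ht}(z).$$
Therefore $E_Y-1\ll\sqrt{Y\,\mathrm{ht}}$. If $Y\,\mathrm{ht}(z)$ exceeds a large constant, then no $\mathrm{Im}\,\gamma z$ lies in $[Y,2Y]$, and $E_Y(z)=0$. This proves the first bound.

For general $\chi$, the right side of (5.3) has $L^2$-norm $\ll(\int|\chi|^2y^{-2}dy)^{1/2}$. This follows from the isometry property of the Eisenstein transform [I, Proposition 7.1] and Plancherel's theorem. Integrating (5.3) against $|G|^2$, we obtain
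$$\int_0^\infty\chi(y)(A(y)-1)\frac{dy}{y^2}\ll\|G\|_4^2\Big(\int_0^\infty|\chi(y)|^2\frac{dy}{y^2}\Big)^{1/2}.$$
The second bound follows by duality. ∎

**5.3. The weighted asymptotic formula.**

**LEMMA 5.3.** *Put $\delta_1=\delta_0/9$. For $r\le K$,*
$$\langle\omega\lambda(r)\Phi_g\rangle_W\ll r^{1/2}K^{-\delta_1+\epsilon}.$$

*Proof.* Let $Y=K^{-2\delta_1}$. Write $\psi(z)=\sum_j\psi_j(y)e(-jx)$, and put $\phi_j(v)=\phi(v)\psi_j(Yv)$. Since $\psi$ is a test function,
$$\phi_j^{(m)}\ll_{m,B}(1+|j|Y)^{-B}.$$
Form $\mathcal E_j$ with the function $\phi_j$. By (5.2),
$$\int_X\psi|G|^4E_Y\,d\mu=2\int_0^\infty\phi_0(y/Y)A(y)^2\frac{dy}y+\sum_{|j|\le K^\epsilon/Y}\mathcal E_j+O(K^{-1}).$$
The larger $j$ were discarded by the bound for $\sup|G|$ in Lemma 5.1.

By Lemma 5.2,
$$\int_Y^{2Y}(A(y)-1)^2\frac{dy}y\ll Y\|G\|_4^4.$$
Since $\|G\|_4\ge1$, replacing $A(y)^2$ by $1$ costs $O(\sqrt Y\|G\|_4^4)$. As $\sqrt{\mathrm{ht}}$ is integrable on $X$, the same lemma gives
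$$\int_0^\infty\phi_0(y/Y)\frac{dy}y=\int_X\psi E_Y\,d\mu=\int_X\psi\,d\mu+O(\sqrt Y).$$
Consequently
$$\Phi_g=\sum_{|j|\le K^\epsilon/Y}\mathcal E_j+O\Big(\sqrt Y\,\|G\|_4^4+\int_X\min\big(1,\sqrt{Y\,\mathrm{ht}}\big)|G|^4d\mu\Big).$$

Multiply by $\omega\lambda(r)\ll K^\epsilon$ and average. Lemmas 4.2(i) and 5.1 give the bound
$$K^\epsilon\big(r^{1/2}Y^{-4}K^{-\delta_0}+\sqrt Y+K^{-1/6}\big)\ll r^{1/2}K^{-\delta_1+\epsilon}.\qquad∎$$

**5.4. Removing the weights.** We use the standard approximation of $1/\omega$ by a short Dirichlet polynomial. It rests on the following zero-density theorem [B-T-Z]. Consider all cuspidal automorphic representations of $GL_3$ over $\mathbf Q$ with trivial central character and analytic conductor at most $C$. For $U\ge2$ and $\frac12\le\sigma\le1$, their $L$-functions have in total
$$O\big((CU)^{c(1-\sigma)+\epsilon}\big)$$
zeros with $\mathrm{Re}\,s\ge\sigma$ and $|\mathrm{Im}\,s|\le U$, where $c$ is absolute.

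The symmetric squares of our forms with $k\le3K$ are distinct such representations, of conductor $O(K^2)$. So there is an absolute $\nu\in(0,\frac14)$ with the following property. Outside a set of $O(K^{1/10})$ *bad* forms, $L(s,\mathrm{sym}^2f)$ has no zero in $\mathrm{Re}\,s\ge1-2\nu$, $|\mathrm{Im}\,s|\le K$.

For the other forms, the Borel–Carathéodory and three circles theorems give
$$L(s,\mathrm{sym}^2f)^{-1}\ll K^\epsilon\qquad(\mathrm{Re}\,s\ge1-\nu,\ |\mathrm{Im}\,s|\le K/2).$$
Write $L(s,\mathrm{sym}^2f)^{-1}=\sum m_f(n)n^{-s}$. Put $R=K^{\delta_1/2}$ and
$$Z_g=\sum_{n\le R\log^2K}\frac{m_f(n)}ne^{-n/R}.$$
Shifting the contour in $\int\Gamma(s)R^sL(1+s,\mathrm{sym}^2f)^{-1}ds$ gives
$$\omega Z_g=1+O(K^\epsilon R^{-\nu})\qquad\text{if $g$ is not bad}.\tag{5.4}$$

The reciprocal of the Euler factor at $p$ is $1-\lambda(p^2)p^{-s}+\lambda(p^2)p^{-2s}-p^{-3s}$. Therefore
$$Z_g=\sum_{r\le R^2\log^4K}z_r\lambda(r),\qquad\sum_r|z_r|\ll\log K,$$
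with coefficients $z_r$ independent of $g$ and $k$. In particular $\omega Z_g\ll K^\epsilon$ for every $g$. Lemma 5.3 gives
$$\langle\omega Z_g\Phi_g\rangle_W\ll K^{-\delta_1/2+\epsilon}.$$

We also have $\Phi_g\ll\|G\|_4^4\le\sup|G|^2$. So (5.4) and Lemma 5.1 give
$$\langle(1-\omega Z_g)\Phi_g\rangle_W\ll K^\epsilon\Big(R^{-\nu}+\frac{K^{1/10}K^{3/2}}{KM}\Big)\ll K^\epsilon\big(R^{-\nu}+K^{-1/15}\big).$$
Adding the last two bounds, we obtain a $\delta_2=\delta_2(\theta)>0$ such that
$$\langle\Phi_g\rangle_W\ll K^{-\delta_2}.\tag{5.5}$$

It remains to pass to a sharp cutoff. Fix $\theta'\in(\frac23,\theta)$ and put $M'=K^{\theta'}$. Take a partition of unity $\sum_iW_0(k/M'-i)=1$, where $W_0\ge0$ is smooth and supported in $[-1,1]$. We use the results above with $(\theta',M')$ in place of $(\theta,M)$.

Apply (5.5) to the $O(M/M')$ pieces supported inside $(K,K+M]$. Only $O(1)$ other pieces meet this interval, and we bound them with absolute values by Lemma 5.1. This gives
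$$\sum_{K<k\le K+M}\ \sum_{g\in\mathcal B_k}\Phi_g\ll KM\,K^{-\delta_2(\theta')}+K^{1+\epsilon}M'.$$
The number of forms in the sum is $\asymp KM$, and $M'/M\le K^{\theta'-\theta}$. Theorem 1.1 follows. ∎
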